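\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\cost}{cost}

\title{Forbidding far-apart planar minors:\\ the coarse Erd\H{o}s--P\'osa property with tight bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chudnovsky, Reinald and Thomass\'e proved that a graph without $k$ pairwise non-adjacent minor models of a planar graph $H$ becomes $H$-minor free after a bounded number of neighborhoods are deleted. Albrechtsen and Davies conjectured a similar statement for every distance.

We prove their conjecture. If $G$ has no $k$ minor models of $H$ pairwise at distance more than $d$, then $O_H(k\log k)$ balls of radius $7d$ hit all $H$-minor models, and $O_H(k)$ balls suffice when $H$ is a forest. The number of balls has the optimal order in $k$ for every planar $H$. For $d=1$ we obtain the same bounds with balls of radius $1$, which is the tight form of the induced Erd\H{o}s--P\'osa property. This case is exceptional: for $d\geq 2$, the radius cannot be less than $\lfloor 3d/2\rfloor$. The main tool is a probability distribution on connected sets, obtained from Kakutani's fixed point theorem.
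\end{abstract}

\section{Introduction}

Erd\H{o}s and P\'osa~\cite{EP} showed that the cycles of a graph with no $k$ disjoint cycles can be hit by $O(k\log k)$ vertices. Robertson and Seymour~\cite{GM5} extended this duality, the \emph{Erd\H{o}s--P\'osa property} (EPP), to the minor models of any planar graph $H$. The order of the best bound is now known: it is $k$ when $H$ is a forest~\cite{FJW}, and $k\log k$ otherwise~\cite{CHJR}.

In the coarse version of the problem, the packed objects must be far from each other, and the hitting set consists of balls. Cycles are well understood. Ahn, Gollin, Huynh and Kwon~\cite{AGHK} treated non-adjacent cycles, with $O(k\log k)$ balls of radius $1$. Dujmovi\'c, Joret, Micek and Morin~\cite{DJMM} treated cycles at distance more than $d$, with $O(k^{18}\operatorname{polylog}k)$ balls of radius $19d$. Chudnovsky, Dujmovi\'c, Joret, Kaul, Micek, Morin and Scott~\cite{CDJKMMS} lowered this to $O(k\log k)$ balls of radius $O(d)$, and extended it to long cycles. Albrechtsen, Bonamy, Bourneuf and Davies~\cite{ABBD} obtained such bounds for fat cycles. Related results on long holes and thetas appear in~\cite{CMPRR}.

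For an arbitrary planar graph $H$, Albrechtsen and Davies conjectured (see~\cite{CRT}) that if $G$ has no $k$ minor models of $H$ pairwise at distance more than $d$, then $f(k)$ balls of radius $g(d)$ hit all $H$-minor models. Chudnovsky, Reinald and Thomass\'e~\cite{CRT} proved the case $d=1$ with $g(1)=1$, known as the \emph{induced EPP}. Their proof uses protrusion replacement and gives no explicit bound on $f$. Larger distances are raised as an open problem in~\cite{ABBD,AJKLP}.

Our main result settles the conjecture, with the same number of balls, up to a constant factor, as in the classical setting. We write $B(X,r)$ for the set of vertices at distance at most $r$ from $X$, and
\[
\ell(x)=\ell_H(x):=\begin{cases}1&\text{if $H$ is a forest,}\\ \log_2(x+2)&\text{otherwise.}\end{cases}
\]

\begin{theorem}\label{thm:main}
For every planar graph $H$ there is a constant $c$ such that, for all integers $k,d\geq1$, every graph $G$ contains either $k$ minor models of $H$ pairwise at distance more than $d$, or a set $X$ of at most $c\,k\,\ell(k)$ vertices such that $G\setminus B(X,7d)$ is $H$-minor free.
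\end{theorem}

Note that the number of balls does not depend on $d$, and the radius depends on neither $k$ nor $H$. For $d=1$, a separate argument brings the radius down to $1$. This gives the theorem of~\cite{CRT} with the optimal bound.

\begin{theorem}\label{thm:induced}
For every planar graph $H$ there is a constant $c$ such that, for every $k\geq1$, every graph $G$ contains either $k$ disjoint and pairwise non-adjacent minor models of $H$, or a set $X$ of at most $c\,k\,\ell(k)$ vertices such that $G\setminus N[X]$ is $H$-minor free.
\end{theorem}

Radius $d$ is thus enough for $d=0$ and $d=1$, and it was observed in~\cite{CDJKMMS} that it is necessary for all $d$. One may hope that it is always enough. This fails for every $d\geq2$, already for cycles.

\begin{theorem}\label{thm:lower}
Let $H$ be a planar graph.
\begin{enumerate}
\item[(i)] For all $k\geq2$ and $R\geq0$, there is a graph with no $k$ disjoint $H$-minor models in which $\Omega_H(k\,\ell(k))$ balls of radius $R$ are needed to hit all $H$-minor models.
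\item[(ii)] If $H$ is connected and has a cycle, then for every $d\geq2$ there are graphs with no three $H$-minor models pairwise at distance more than $d$, in which arbitrarily many balls of radius $\lfloor3d/2\rfloor-1$ are needed to hit all $H$-minor models.
\end{enumerate}
\end{theorem}

\paragraph{Structure of the paper}
The two proofs are sketched below. Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:prot} shows that every graph has a minor of linear size which retains a constant fraction of its hitting number. Section~\ref{sec:balanced} contains the fixed point argument. Theorems~\ref{thm:main}, \ref{thm:induced} and~\ref{thm:lower} are proved in Sections~\ref{sec:far}, \ref{sec:induced} and~\ref{sec:lower}.

\subsection{Overview of the coarse Erd\H{o}s--P\'osa property}

We would like to choose the models one at a time, each far from the previous ones. The obstacle is that a model can be very long, and so close to almost everything. We therefore build a measure of total mass about $w=\Theta(k\,\ell(k))$ on connected sets, called \emph{pieces}, such that each piece and each short path is close to only $O(1)$ mass. We then show that $O(\ell(w))$ pieces and short paths contain a model, even after a small fraction of the mass is discarded. The greedy choice can now be repeated $\Omega(w/\ell(w))$ times.

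To find the pieces, we start from a \emph{frame}: at most $w$ disjoint connected sets, of which a constant fraction must be deleted to destroy all the models they contain. We shrink each set of the frame until it is close to little mass. If few sets have to shrink, the frame still provides a small model. If many do, then many pieces sit at a threshold, so each of them is close to a large constant amount of mass. This yields a dense auxiliary graph, and dense graphs have small minors. The definition is circular, since shrinking the sets changes the measure, and this is what the fixed point theorem resolves. The balls of the hitting set enter only to let the frame avoid the places where mass accumulates.

\subsection{Overview of the induced Erd\H{o}s--P\'osa property}

Take a minimum set $X$ such that $G\setminus N[X]$ is $H$-minor free, and contract $N[X]$ onto $X$. If the resulting graph has an $H$-hitting set much smaller than $X$, then it breaks into $\Omega(|X|)$ non-adjacent parts, each containing a model of $G$. Otherwise, we find a model whose deletion, together with its neighborhood, lowers the optimum by only $O(\ell(|X|))$, and we apply induction. This follows the spirit of~\cite{CHJR}, where models of logarithmic size drive the induction.

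\paragraph{Concluding remarks.}
We do not determine the best constant in the radius, which lies between $3/2$ and $7$ when $H$ is connected and has a cycle. We also make no attempt to optimize the dependence on $H$; for long cycles, the bound of~\cite{CDJKMMS} is better in this respect. Topological fixed point arguments have been used before to compare packing and piercing numbers, notably for $d$-intervals~\cite{Kaiser}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and $H$ is non-empty. A set of vertices is \emph{connected} if it is non-empty and induces a connected subgraph. We identify a minor model with the union of its branch sets. An \emph{$H$-hitting set} of $G$ is a set $X$ such that $G\setminus X$ is $H$-minor free. We denote by $\tau_H(G)$ the minimum size of such a set, and by $\nu_H(G)$ the maximum number of disjoint $H$-minor models. The parameter $\tau_H$ does not increase under taking minors. Constants hidden in $O(\cdot)$ depend only on $H$.

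\begin{theorem}[Robertson and Seymour~\cite{GM1,GM5}]\label{thm:grid}
For every planar $H$ there is an integer $t\geq1$ such that every $H$-minor free graph has a tree-decomposition with bags of size at most $t$. If $H$ is a forest, it can be taken to be a path-decomposition.
\end{theorem}

In particular, an $H$-minor free graph on $n$ vertices has at most $tn$ edges.

\begin{theorem}[\cite{CHJR}, and \cite{FJW} for forests]\label{thm:classical}
For every planar $H$ there is $c_0$ such that $\tau_H(G)\leq c_0\,\nu_H(G)\,\ell(\nu_H(G))$ for every graph $G$.
\end{theorem}

\begin{corollary}\label{cor:small}
If $\tau_H(G)>0$ and $Y$ is an $H$-hitting set of $G$ with $|Y|\leq N$, then some $H$-minor model has at most $c_0\,\ell(N)\,N/\tau_H(G)$ vertices in $Y$.
\end{corollary}

\begin{proof}
We have $1\leq\nu_H(G)\leq N$, and some model in a maximum packing has at most $N/\nu_H(G)$ vertices in $Y$. Apply Theorem~\ref{thm:classical}.
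\end{proof}

\begin{theorem}[Fiorini, Joret, Theis and Wood~\cite{FJTW}]\label{thm:dense}
For every $p$ there is $c_p$ such that every $n$-vertex graph of average degree at least $2^p$ has a $K_p$-minor model with at most $c_p\log n$ vertices.
\end{theorem}

Call a graph $J$ \emph{forcing} if the following holds. Let $(S_v)_{v\in V(J)}$ be connected sets in a graph $G$, such that each vertex of $G$ lies in at most two of them, and $S_u$ and $S_v$ intersect or are adjacent whenever $uv\in E(J)$. Then $G[\bigcup_vS_v]$ has an $H$-minor. Taking singletons shows that a forcing graph has an $H$-minor.

\begin{lemma}\label{lem:forcing}
There is an integer $\Delta\geq2t$ such that, for $N\geq1$, every graph with at most $N$ vertices and at least $\Delta N$ edges has a forcing subgraph without isolated vertices that has $O(\ell(N))$ vertices and edges.
\end{lemma}

\begin{proof}
Suppose that $G[\bigcup_vS_v]$ is $H$-minor free, and take its decomposition from Theorem~\ref{thm:grid}. Replacing each vertex $x$ in each bag by the indices $v$ with $x\in S_v$ gives a decomposition of $J$ with bags of size at most $2t$. Hence $J$ is forcing if it has a $K_{2t+1}$-minor, and Theorem~\ref{thm:dense} applies. If $H$ is a forest, then any fixed tree of path-width at least $2t$ is forcing. A graph as in the statement has a subgraph of minimum degree at least $\Delta$, so it contains this tree when $\Delta$ is large.
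\end{proof}

The next lemma is standard, see~\cite{GM5}.

\begin{lemma}\label{lem:trees}
Let $T$ be a tree.
\begin{enumerate}
\item[(i)] A family of subtrees of $T$ with no $j$ disjoint members is hit by fewer than $j$ nodes.
\item[(ii)] Given $\kappa$ families, each consisting of $\kappa k$ disjoint subtrees of $T$, one can select $k$ members from each so that all selected subtrees are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
Root $T$. Repeatedly select a subtree whose top node is deepest, and discard the subtrees that meet it. They all contain this top node, which proves (i). For (ii), drop a family once it has supplied $k$ members, and note that each selection costs each family at most one member.
\end{proof}

In a tree-decomposition, the nodes whose bags meet a connected set form a subtree, which we call its \emph{trace}. Applying (i) to the traces of the connected sets with at least $p$ vertices in $X$ gives the following.

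\begin{corollary}\label{cor:separator}
Let $G$ be $H$-minor free, $X\subseteq V(G)$ and $p\geq1$. One can delete at most $t|X|/p$ vertices of $G$ so that every component has fewer than $p$ vertices in $X$.
\end{corollary}

Finally, we use Kakutani's theorem~\cite{Kakutani}: if $\Phi$ maps each point of a simplex to a non-empty convex subset of that simplex, and has a closed graph, then $\sigma\in\Phi(\sigma)$ for some $\sigma$.

Every planar graph is a minor of a connected planar graph of maximum degree at most $3$, and every forest is a minor of a tree of maximum degree at most $3$. Until Lemma~\ref{lem:transfer}, \emph{we assume that $H$ is connected, planar, and of maximum degree at most $3$}. We keep the constants $t$ and $\Delta$, and set $m:=t(t+1)\Delta$ and $q:=m+t$.

\section{Protrusions and linear-size minors}\label{sec:prot}

We first enlarge a hitting set so that the remaining components have small boundaries, unless a dense minor appears. The proof adapts the bag-marking procedure of Kim et al.~\cite{KLPRRSS}, with a cap on the number of times a vertex is used.

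\begin{lemma}\label{lem:marking}
Let $X$ be an $H$-hitting set of $G$ of size $n\geq1$, and let $\Lambda\geq1$ be an integer. There are sets $Y\supseteq X$ and $Z\subseteq Y$, with $|Y|\leq(t+1)n$, $|Z|\leq mn/\Lambda$, and $Z=\emptyset$ if $\Lambda>n$, such that one of the following holds. Here a component of $G\setminus Y$ is \emph{good} if it has fewer than $q$ neighbors outside $Z$.
\begin{enumerate}
\item[(a)] All components of $G\setminus Y$ are good.
\item[(b)] $G$ has a minor $J$ with at most $(t+1)n$ vertices, at least $\Delta(t+1)n$ edges, and maximum degree at most $m+t\Lambda$. Each of its branch sets consists of at most $t$ vertices of $Y$ together with vertices of good components.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a rooted tree-decomposition of $G\setminus X$ with bags $T_u$ of size at most $t$. Let $V_u$ be the union of the bags of $u$ and of its descendants. Start with $Y=X$ and $U=V(G)\setminus X$. We will \emph{charge} vertices of $Y$, and $Z$ always denotes the set of vertices charged $\Lambda$ times.

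Perform the following step as long as possible, but at most $n$ times. Among the connected sets $D\subseteq U$ with at least $m$ neighbors in $Y\setminus Z$, choose one such that the top node $u$ of its trace is deepest. Charge $m$ of these neighbors, add $T_u\cap U$ to $Y$, and remove $V_u$ from $U$. The bounds on $Y$ and $Z$ follow at once.

A vertex of $V_u\setminus T_u$ has all its neighbors in $V_u\cup X$. Hence $N(U)\subseteq Y$ holds throughout. Consider a step, and a component $K$ of $G[(V_u\cap U)\setminus T_u]$ just before it. The trace of $K$ lies strictly below $u$, so $K$ has fewer than $m$ neighbors in $Y\setminus Z$. Its other neighbors are in $Z$ or in $T_u\cap U$. Thus $K$ is a good component of $G\setminus Y$ after this step, and it remains one.

If fewer than $n$ steps are made, then the components of the final $G[U]$ are good as well, and (a) holds. Otherwise, let $D_1,\dots,D_n$ be the chosen sets. Each $D_i$ lies in the part removed from $U$ at step $i$. So these sets are disjoint, and each consists of between $1$ and $t$ vertices of $Y$ and of vertices of good components. The branch sets of $J$ are the $D_i$ and the singletons of the other vertices of $Y$. Join $D_i$ to the branch sets containing the vertices charged at step $i$. There are at least $m/t$ of these, and each is a singleton of the second kind or some $D_j$ with $j<i$. Hence $J$ has at least $mn/t=\Delta(t+1)n$ edges. It has at most $|Y|$ vertices, and its degrees are at most $m+t\Lambda$.
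\end{proof}

Fomin, Lokshtanov, Misra and Saurabh~\cite{FLMS} showed that every graph has a minor of size polynomial in $\tau_H$ with the same value of $\tau_H$. We need linear size, and can afford to lose a constant factor.

\begin{lemma}\label{lem:linear}
There is an integer $C$ such that every graph $G$ with $\tau:=\tau_H(G)\geq1$ has a minor $G^*$ with $|V(G^*)|\leq C\tau$ and $\tau_H(G^*)\geq\tau/C$.
\end{lemma}

\begin{proof}
We take $C$ large in terms of $H$. Apply Lemma~\ref{lem:marking} to a minimum hitting set $X$ with $\Lambda=8m$, so that $|Z|\leq\tau/8$. In case (b), deleting a minimum hitting set of $J$ leaves at most $t(t+1)\tau$ edges. Thus $(m+t\Lambda)\,\tau_H(J)\geq(\Delta-t)(t+1)\tau\geq\tau$, and we take $G^*=J$.

Assume (a), and let $\Lambda':=32t(t+1)$. We build a graph $J$ on $Y\setminus Z$, starting with no edges and examining the components of $G\setminus Y$ in turn. If a component has two neighbors in $Y\setminus Z$ which are non-adjacent in $J$ and both have degree less than $\Lambda'$ in $J$, we add one such pair to $J$ and \emph{keep} the component. Obtain $G^*$ from $G\setminus Z$ by contracting each kept component and deleting the others. It has at most $(1+\Lambda')|Y|\leq C\tau$ vertices, so we may assume that $\tau_H(G^*)<\tau/C$. We show that $G$ then has many disjoint models.

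As $J$ is a minor of $G^*$, it has at most $t|Y|+\Lambda'\tau/C$ edges. So the set $Z_1$ of its vertices of degree $\Lambda'$ has size at most $\tau/16+2\tau/C\leq\tau/8$. Let $p:=16qt$. By deleting a minimum hitting set and then using Corollary~\ref{cor:separator}, we find $Z^*\subseteq V(G^*)$ of size at most $\tau/C+\tau/(16q)\leq\tau/(8q)$ such that every component of $G^*\setminus Z^*$ has fewer than $p$ vertices in $X$. Obtain $Z_2\subseteq Y$ from $Z^*$ by replacing each contracted component by its neighbors in $G^*$. Then $|Z_2|\leq\tau/8$, and $Z':=Z\cup Z_1\cup Z_2$ has size at most $\tau/2$.

Let $y,y'\in Y\setminus Z'$ be distinct neighbors of a component $K$ of $G\setminus Y$. Either $K$ was kept or, since $y,y'\notin Z_1$, we have $yy'\in E(J)$. In both cases $y$ and $y'$ are neighbors of a common kept component, which is not in $Z^*$ since $y\notin Z_2$. It follows that vertices of $Y$ in the same component of $G\setminus Z'$ are in the same component of $G^*\setminus Z^*$. So every component of $G\setminus Z'$ has fewer than $p$ vertices in $X$.

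Suppose that $j$ of these components have an $H$-minor; note that $j\leq\tau$. Since $H$ is connected, $Z'$ and the vertices of $X$ in these $j$ components form a hitting set. Hence $j\geq\tau/(2p)$, and the disjoint union of $j$ copies of $H$ is the required minor.
\end{proof}

\section{Balanced distributions}\label{sec:balanced}

In this section we fix a graph $G$, an integer $d\geq1$, and a positive multiple $w$ of the constant $C$ of Lemma~\ref{lem:linear}. We use the following parameters.
\begin{itemize}
\item The radii are $s:=\lfloor d/10\rfloor$, $r:=2d+s$ and $R:=3r+2s=6d+5s$.
\item The thresholds are $a:=48\Delta C^2$ and $b:=9600\,a\Delta C^2$. They depend only on $H$.
\item We set $\eta:=w/(12C^2)$.
\end{itemize}
Throughout the section, we assume that
\begin{equation}\label{eq:assume}
G\setminus B(X,R)\text{ has an $H$-minor for every set $X$ of at most $2w$ vertices.}
\end{equation}

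A set is \emph{scattered} if its vertices are pairwise at distance more than $2(r+s)$. By~\eqref{eq:assume}, there is a scattered set of size $w$. A \emph{frame} is a family $\mathcal F$ of at most $w$ disjoint connected sets such that the graph $G/\mathcal F$, obtained by contracting them and deleting all other vertices, satisfies $\tau_H(G/\mathcal F)\geq12\eta$.

If $|X|\leq w$, then $\tau_H(G\setminus B(X,R))>w$ by~\eqref{eq:assume}. So $G\setminus B(X,R)$ has an induced subgraph with $\tau_H$ exactly $w/C$, and Lemma~\ref{lem:linear} shows that
\begin{equation}\label{eq:frame}
\text{for every $X$ with $|X|\leq w$, some frame avoids $B(X,R)$.}
\end{equation}

\subsection{The fixed point}

A \emph{configuration} consists of a scattered set $S$ of size $w$, a frame $\mathcal F$, and a connected set $A_F\subseteq F$ for each $F\in\mathcal F$. We call the vertices of $S$ its \emph{hubs}, and the sets $A_F$ its \emph{pieces}.

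Let $\sigma$ be a probability distribution on the finite set of configurations. Let $\pi(x)$ be the probability that $x$ is a hub, and $\mu(A)$ the probability that $A$ is a piece. We view $\pi$ and $\mu$ as measures, of total mass $w$ and at most $w$ respectively. For $W\subseteq V(G)$, define
\[
\alpha(W):=\pi(B(W,r)),\qquad
\beta(W):=\mu\{A:A\cap W\neq\emptyset\},\qquad
\lambda(W):=\mu\{A:\dist(A,W)\leq2d\}.
\]
These functions are monotone and subadditive. We also set
\[
\cost(W):=\max\Bigl(\frac{\alpha(W)}a,\frac{\beta(W)}a,\frac{\lambda(W)}b\Bigr),\qquad
\load(v):=\mu\{A:\dist(v,A)\leq r\}.
\]
Let $\theta$ be the maximum of $\min_{x\in S}\load(x)$ over all scattered sets $S$ of size $w$. All these quantities are continuous functions of $\sigma$. A configuration is \emph{valid} for $\sigma$ if:
\begin{enumerate}
\item[(V1)] each of its hubs has load at least $\theta$;
\item[(V2)] each vertex at distance at most $r$ from $\bigcup\mathcal F$ has load at most $\theta$;
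\item[(V3)] for each $F\in\mathcal F$, some $v\in A_F$ satisfies $\cost(A_F\setminus\{v\})\leq1$;
\item[(V4)] for each $F\in\mathcal F$, either $A_F=F$ or $\cost(A_F)\geq1$.
\end{enumerate}
We say that $\sigma$ is \emph{balanced} if every configuration in its support is valid for $\sigma$.

\begin{lemma}\label{lem:fixed}
There is a balanced distribution.
\end{lemma}

\begin{proof}
We first show that every $\sigma$ has a valid configuration. Choose $S$ attaining $\theta$. Let $X$ be a maximal scattered set among the vertices of load more than $\theta$. Then $|X|<w$ by the definition of $\theta$, and all these vertices lie in $B(X,2(r+s))$. As $R=2(r+s)+r$, the frame $\mathcal F$ given by~\eqref{eq:frame} satisfies (V2). Order each $F\in\mathcal F$ so that all its non-empty initial segments are connected. Let $A_F$ be the first segment of cost at least $1$, or $F$ if there is none. Then (V3) and (V4) hold.

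Let $\Phi(\sigma)$ be the set of distributions supported on configurations valid for $\sigma$. It is non-empty and convex. The distributions for which a given configuration is valid form a closed set, since they are described by finite unions and intersections of non-strict inequalities. Hence $\Phi$ has a closed graph, and Kakutani's theorem applies.
\end{proof}

Fix a balanced $\sigma$. From now on, hubs and pieces are those of the configurations in its support. A path is \emph{short} if it has at most $r$ edges.

\begin{lemma}\label{lem:bounds}
Every vertex has load at most $2a$. Every piece $A$ satisfies $\alpha(A)\leq2a$, $\beta(A)\leq3a$ and $\lambda(A)\leq2b$. Every short path $P$ satisfies $\alpha(P)\leq20$ and $\lambda(P)\leq40a$.
\end{lemma}

\begin{proof}
A ball of radius $r+s$ contains at most one vertex of a scattered set, so it has $\pi$-mass at most $1$. With (V3), this gives $\alpha(A)\leq a+1$ for every piece $A$. By (V1) and double counting,
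\[
w\theta\leq\sum_x\pi(x)\load(x)=\sum_A\mu(A)\,\alpha(A)\leq w(a+1).
\]
A vertex of positive load is within distance $r$ of a piece, so by (V2) its load is at most $\theta\leq2a$. Since $\beta(\{v\})\leq\lambda(\{v\})\leq\load(v)$, the bounds on $\beta(A)$ and $\lambda(A)$ follow from (V3).

A short path $P$ has at most $2d+s+1\leq21s+19\leq20(2s+1)$ vertices. It is therefore covered by at most $20$ balls of radius $s$. Each such ball, with center $v$, contributes at most $1$ to $\alpha(P)$ and at most $\load(v)$ to $\lambda(P)$.
\end{proof}

\subsection{Finding one more model}

\begin{lemma}\label{lem:onemore}
Let $W\subseteq V(G)$ satisfy $\alpha(W)\leq\eta/12$ and $\lambda(W)\leq\eta/12$. Then there is an $H$-minor model at distance more than $d$ from $W$ which is contained in the union of $O(\ell(w))$ pieces and short paths.
\end{lemma}

\begin{proof}
A piece is \emph{dead} if it is within distance $2d$ of $W$, and a hub is \emph{dead} if it is within distance $r$ of $W$. The others are \emph{live}. The dead pieces have $\mu$-mass at most $\eta/12$, and the dead hubs have $\pi$-mass at most $\eta/12$.

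If a path of length $L$ comes within distance $d$ of $W$, then the distances from its two ends to $W$ sum to at most $L+2d$. So the following are at distance more than $d$ from $W$: live pieces, short paths from a live piece to a live hub, and paths of length at most $2d$ between two live pieces. We only use sets of these three kinds. There are four cases.

\medskip\noindent\emph{Case 1: the pieces with $\alpha(A)\geq a$ have mass at least $\eta$.}
Give weight $\mu(A)\pi(x)$ to each pair $(A,x)$ with $\dist(A,x)\leq r$. The total weight is at least $a\eta$. By Lemma~\ref{lem:bounds}, the pairs with a dead member weigh at most $2\cdot2a\cdot\eta/12$. So the live pairs weigh at least $a\eta/2=2\Delta w$.

Sample two configurations independently. Form the bipartite graph between the live pieces of the first and the live hubs of the second, where adjacency means distance at most $r$. It has at most $2w$ vertices and, for some outcome, at least $2\Delta w$ edges. Let $J$ be its forcing subgraph from Lemma~\ref{lem:forcing}. For each edge $Ax$ of $J$, choose a shortest path from $x$ to $A$. Represent each piece by itself, and each hub by the union of its chosen paths. The pieces are disjoint, as they come from one frame. The sets representing the hubs are disjoint, as they lie in balls of radius $r$ around a scattered set. So each vertex lies in at most two of these sets, and their union contains the required model.

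\medskip\noindent\emph{Case 2: the pieces with $\beta(A)\geq a$ have mass at least $\eta$.}
Give weight $\mu(A)\mu(A')$ to each ordered pair of pieces. The intersecting pairs of live pieces weigh at least $a\eta-2\cdot3a\cdot\eta/12=2\Delta w$. Sample two configurations independently, and form the bipartite intersection graph between the live pieces of the first and those of the second. For some outcome it has at least $2\Delta w$ edges. Each vertex of $G$ lies in at most one piece on each side, so we conclude by Lemma~\ref{lem:forcing} as before.

\medskip\noindent\emph{Case 3: the pieces with $\lambda(A)\geq b$ have mass at least $\eta$.}
Call two pieces \emph{linked} if they are live, disjoint, and at distance at most $2d$. With the weights of Case~2, the linked ordered pairs weigh at least
\[
b\eta-2\cdot2b\cdot\eta/12-3aw\geq b\eta/2,
\]
since $3aw=36aC^2\eta\leq b\eta/6$. For each linked pair, fix a shortest path $P(A,A')=P(A',A)$ between its members.

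Let $N:=\lceil w/(100a)\rceil+1\leq2w$. Sample $A_1,\dots,A_N$ independently, each equal to $A$ with probability $\mu(A)/w$, and empty with the remaining probability. Define a graph on $\{1,\dots,N\}$ by joining $i$ and $j$ if $A_i$ and $A_j$ are linked, and no $A_g$ with $g\notin\{i,j\}$ meets $A_i\cup A_j$ or comes within distance $2d$ of $P(A_i,A_j)$. Given linked $A_i$ and $A_j$, Lemma~\ref{lem:bounds} shows that the last condition fails with probability at most $(N-2)(6a+40a)/w\leq1/2$. The expected number of edges is thus at least
\[
\binom N2\cdot\frac{b\eta}{2w^2}\cdot\frac12\;\geq\;N\cdot\frac{b\eta}{800\,aw}\;=\;\Delta N.
\]
Fix an outcome with this many edges, and a forcing subgraph $J$ from Lemma~\ref{lem:forcing}. Since $J$ has no isolated vertex, the pieces $A_i$ with $i\in V(J)$ are disjoint. The paths of the edges of $J$ are disjoint too: if the path of $ij$ met the path of another edge, with an end $g\notin\{i,j\}$, then $A_g$ would be within distance $2d$ of $P(A_i,A_j)$. Add each path to the piece at one of its ends. Each vertex lies in at most two of the resulting sets, so their union contains the required model.

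\medskip\noindent\emph{Case 4: none of the above holds.}
Then the pieces of cost at least $1$ have mass less than $3\eta$. By (V4), the expected number of $F\in\mathcal F$ such that $A_F\neq F$ or $A_F$ is dead is less than $4\eta$. Choose a configuration in the support with fewer than $4\eta$ such sets, and delete them from $G/\mathcal F$. The remaining graph has at most $w$ vertices, all of which are live pieces, and it has $\tau_H\geq8\eta$. By Corollary~\ref{cor:small}, applied with $Y$ its whole vertex set, it has an $H$-minor model on $O(\ell(w))$ vertices. The union of the corresponding pieces contains the required model.
\end{proof}

\section{Coarse Erd\H{o}s--P\'osa property for planar minors}\label{sec:far}

We begin with the case considered so far.

\begin{theorem}\label{thm:connected}
Let $H$ be connected, planar, and of maximum degree at most $3$. If $G$ has no $k$ minor models of $H$ pairwise at distance more than $d\geq1$, then $G\setminus B(X,6d+5\lfloor d/10\rfloor)$ is $H$-minor free for some set $X$ of size $O(k\,\ell(k))$.
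\end{theorem}

\begin{proof}
By Lemma~\ref{lem:bounds} and subadditivity, there is $c_1$, depending only on $H$, such that every model $M$ given by Lemma~\ref{lem:onemore} satisfies $\alpha(M),\lambda(M)\leq c_1\ell(w)$. Choose a positive multiple $w$ of $C$ with $w\geq144\,C^2c_1\,k\,\ell(w)$. This is possible with $w=O(k\,\ell(k))$, and it gives $k\,c_1\ell(w)\leq\eta/12$.

Suppose that~\eqref{eq:assume} holds, and fix a balanced distribution. Apply Lemma~\ref{lem:onemore} $k$ times, where $W$ is the union of the models already found. This yields $k$ models pairwise at distance more than $d$, a contradiction. So~\eqref{eq:assume} fails, which gives a set $X$ of size at most $2w$.
\end{proof}

The next lemma removes the restrictions on $H$.

\begin{lemma}\label{lem:transfer}
Let $H$ and $H'$ be any planar graphs. Suppose that $G$ has no $k$ minor models of $H$ pairwise at distance more than $d$, and that $G\setminus B(X,R)$ is $H'$-minor free. Then there is a set $X'$ of size $O_{H,H'}(k)$ such that $G\setminus B(X\cup X',R+\lfloor d/2\rfloor)$ is $H$-minor free.
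\end{lemma}

\begin{proof}
Let $e:=\lfloor d/2\rfloor$, and let $H_1,\dots,H_\kappa$ be the components of $H$. Fix a tree-decomposition of $G\setminus B(X,R)$ whose bags have size bounded in terms of $H'$. If $M$ is an $H_i$-minor model avoiding $B(X,R+e)$, then $B(M,e)$ is a connected set avoiding $B(X,R)$. Let $\mathcal T_i$ be the family of traces of these sets $B(M,e)$.

If $B(M,e)$ and $B(M',e)$ have disjoint traces, then they are disjoint and non-adjacent, so $\dist(M,M')\geq2e+2>d$. By Lemma~\ref{lem:trees}(ii), some $\mathcal T_i$ therefore has no $\kappa k$ disjoint members. By Lemma~\ref{lem:trees}(i), it is hit by fewer than $\kappa k$ nodes. Let $X'$ be the union of their bags. Every $H_i$-minor model avoiding $B(X,R+e)$ is within distance $e$ of $X'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H'$ be a connected planar graph of maximum degree at most $3$ having $H$ as a minor, chosen to be a tree if $H$ is a forest. Then $\ell_{H'}=\ell_H$, and every $H'$-minor model contains an $H$-minor model. Apply Theorem~\ref{thm:connected} to $H'$, and then Lemma~\ref{lem:transfer}. The resulting radius is $6d+5\lfloor d/10\rfloor+\lfloor d/2\rfloor\leq7d$.
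\end{proof}

\section{Induced Erd\H{o}s--P\'osa property with tight bounds}\label{sec:induced}

Let $\gamma(G)$ be the minimum size of a set $X$ such that $G\setminus N[X]$ is $H$-minor free. Let $\rho(G)$ be the maximum number of disjoint and pairwise non-adjacent $H$-minor models.

\begin{lemma}\label{lem:dichotomy}
Let $H$ be connected, planar, and of maximum degree at most $3$, and suppose that $\gamma:=\gamma(G)\geq1$. Then either $\gamma\leq8t\rho(G)$, or there is a set $M$ containing an $H$-minor model such that $\gamma\leq\gamma(G\setminus N[M])+O(\ell(\gamma))$.
\end{lemma}

\begin{proof}
Let $X$ attain $\gamma$. Partition $N[X]$ into stars, one centered at each $x\in X$, and contract each star onto its center. Call the resulting graph $G'$. Then $V(G')\subseteq V(G)$, and $G'\setminus X=G\setminus N[X]$ is $H$-minor free.

Suppose first that $\tau_H(G')\leq\gamma/4$. By Corollary~\ref{cor:separator} with $p=4t$, there is $Q\subseteq V(G')$ with $|Q|\leq\gamma/2$ such that every component of $G'\setminus Q$ has fewer than $4t$ vertices in $X$. Uncontracting these components gives pairwise non-adjacent sets of $G$ that cover $V(G)\setminus N[Q]$. At most $\rho(G)$ of them contain a model. Add to $Q$ the vertices of $X$ in those that do. The closed neighborhood of the resulting set hits all models of $G$, so $\gamma\leq\gamma/2+4t\rho(G)$, as required.

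Now suppose that $\tau_H(G')>\gamma/4$. Apply Lemma~\ref{lem:marking} to $G'$ and $X$ with $\Lambda=\gamma+1$, so that $Z=\emptyset$. Then $G'$ has an $H$-minor model with $O(\ell(\gamma))$ vertices in $Y$ and all other vertices in good components. Indeed, this follows from Corollary~\ref{cor:small} in case (a), and from Lemma~\ref{lem:forcing} applied to $J$ in case (b). As $H$ has maximum degree at most $3$, this model contains a subdivision $M'$ of $H$.

Let $K$ be the union of the components of $G'\setminus Y$ that meet $M'$. Since $M'$ is connected and lies in none of them, each of them is joined to $Y$ by an edge of $M'$. So there are at most $3|V(M')\cap Y|$ of them, and $K$ has $O(\ell(\gamma))$ neighbors in $G'$.

For each edge of $M'$, choose a corresponding edge of $G$. Let $M$ consist of $V(M')$ and the ends of these edges. This adds at most three vertices from each star used by $M'$, and $G[M]$ has an $H$-minor. Let $Q:=(M\setminus K)\cup N_{G'}(K)$, so that $|Q|=O(\ell(\gamma))$. In $G$, we have $N(K)\subseteq N[Q]$ and $N[M]\subseteq K\cup N[Q]$.

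Consider an $H$-minor model of $G$ avoiding $N[Q]$. It is connected, and it is not contained in $K$ because $K$ avoids $N[X]$. It is therefore disjoint from $K$, and hence from $N[M]$. Thus $\gamma\leq|Q|+\gamma(G\setminus N[M])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:induced}]
Lemma~\ref{lem:transfer} does not increase the radius when $d=1$. So, as in the proof of Theorem~\ref{thm:main}, we may assume that $H$ is as in Lemma~\ref{lem:dichotomy}. Let $c_2\geq8t$ be at least the constant hidden in that lemma. We show by induction on $|V(G)|$ that $\gamma\leq c_2\,\rho\,\ell(\gamma)$, where $\gamma=\gamma(G)$ and $\rho=\rho(G)$.

We may assume that $\gamma\geq1$ and that the second outcome of Lemma~\ref{lem:dichotomy} holds. Let $\gamma':=\gamma(G\setminus N[M])$. Since $\rho(G\setminus N[M])\leq\rho-1$, induction gives $\gamma'\leq c_2(\rho-1)\ell(\gamma')$. If $\gamma'\leq\gamma$, then $\gamma\leq\gamma'+c_2\ell(\gamma)\leq c_2\rho\,\ell(\gamma)$. If $\gamma'>\gamma$, then $\gamma/\ell(\gamma)\leq\gamma'/\ell(\gamma')\leq c_2\rho$, because $x/\ell(x)$ is increasing.

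When $\rho<k$, the inequality $\gamma\leq c_2\,k\,\ell(\gamma)$ yields $\gamma=O(k\,\ell(k))$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
If $H$ is a forest, or if $k$ is bounded, take $k-1$ disjoint copies of $H$. Otherwise we use the classical example, see~\cite{CHJR}. There are $n$-vertex graphs of girth $\Omega(\log n)$ and tree-width $\Omega(n)$. For a suitable $n=\Theta(k\log k)$, such a graph $G_0$ has no $k$ disjoint cycles, and $\tau_H(G_0)=\Omega(k\log k)$ by Theorem~\ref{thm:grid}. Subdivide each edge $2R$ times. There are still no $k$ disjoint cycles. Each ball of radius $R$ is contained in the set formed by one vertex $v$ of $G_0$ and the interiors of the subdivided edges at $v$. So at least $\tau_H(G_0)$ balls are needed.
\end{proof}

The next construction adds a second layer of paths to the example of~\cite{CDJKMMS}.

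\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Let $H_1,\dots,H_n$ be disjoint copies of a subdivision of $H$, long enough that each $H_i$ has $n-1$ vertices, called \emph{ports}, which lie on a cycle and are pairwise at distance more than $3d$ in $H_i$. For all $i<j$, join a port of $H_i$ to a port of $H_j$ by a path of length $d$, using each port once. Let $x_{ij}$ be the vertex of this path at distance $\lfloor d/2\rfloor$ from $H_i$. It is an internal vertex since $d\geq2$. Let $S$ be the set of all $x_{ij}$, and join every two vertices of $S$ by a new path of length $d$. Call this graph $G$. The components of $G\setminus S$ are paths, and graphs $H_i^+$ consisting of $H_i$ with pendant paths.

Two models meeting $S$ are at distance at most $d$. A model avoiding $S$ lies in some $H_i^+$. This graph has the same cycle rank as $H$, and the cycle rank does not increase under taking minors. So the model contains every vertex that lies on a cycle of $H_i$, and in particular all its ports. Hence two models avoiding $S$ are also at distance at most $d$. Thus no three models are pairwise at distance more than $d$.

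Consider a ball with center $v$ and radius less than $d+\lfloor d/2\rfloor$, and suppose that it meets $H_i$. Vertices of $S$ are at distance at least $d$ from each other, and at least $\lfloor d/2\rfloor$ from $H_i$. So a shortest path from $v$ to $H_i$ contains at most one vertex of $S$. If it contains none, then $v\in H_i^+$. If it contains $x_{jg}$, then $i\in\{j,g\}$. Moreover, $x_{jg}$ is either $v$ or is reached from $v$ through the component of $G\setminus S$ containing $v$. There are at most two such vertices of $S$, because the ports of each copy are more than $3d$ apart in that copy. So the ball meets at most five of the graphs $H_i$, and at least $n/5$ balls are needed.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AGHK} J.~Ahn, J.~P. Gollin, T.~Huynh and O.~Kwon. A coarse Erd\H{o}s--P\'osa theorem. In \emph{Proc.\ SODA}, 2025.

\bibitem{AJKLP} J.~Ahn, L.~Jaffke, O.~Kwon, P.~T. de Lima and H.~Park. An Erd\H{o}s--P\'osa theorem for induced packings of even cycles. arXiv:2610.22967, 2026.

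\bibitem{ABBD} S.~Albrechtsen, M.~Bonamy, R.~Bourneuf and J.~Davies. The coarse Erd\H{o}s--P\'osa theorem. arXiv:2609.29414, 2026.

\bibitem{CHJR} W.~Cames van Batenburg, T.~Huynh, G.~Joret and J.-F. Raymond. A tight Erd\H{o}s--P\'osa function for planar minors. \emph{Advances in Combinatorics}, 2019:2.

\bibitem{CDJKMMS} M.~Chudnovsky, V.~Dujmovi\'c, G.~Joret, R.~Kaul, P.~Micek, P.~Morin and A.~Scott. Far-apart Erd\H{o}s--P\'osa property of long cycles. arXiv:2607.12136, 2026.

\bibitem{CRT} M.~Chudnovsky, A.~Reinald and S.~Thomass\'e. Forbidding anticomplete planar minors: Induced Erd\H{o}s--P\'osa property and Maximum Independent Set in QP. arXiv:2607.09646, 2026.

\bibitem{CMPRR} J.~Czy\.zewska, T.~Masa\v{r}\'ik, M.~Pilipczuk, A.~Reinald and P.~Rz\k{a}\.zewski. Induced Erd\H{o}s--P\'osa property for long holes, long thetas, and beyond. arXiv:2607.07697, 2026.

\bibitem{DJMM} V.~Dujmovi\'c, G.~Joret, P.~Micek and P.~Morin. Erd\H{o}s--P\'osa property of cycles that are far apart. arXiv preprint, 2024.

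\bibitem{EP} P.~Erd\H{o}s and L.~P\'osa. On independent circuits contained in a graph. \emph{Canad.\ J. Math.}, 17:347--352, 1965.

\bibitem{FJTW} S.~Fiorini, G.~Joret, D.~O. Theis and D.~R. Wood. Small minors in dense graphs. \emph{European J. Combin.}, 33:1226--1245, 2012.

\bibitem{FJW} S.~Fiorini, G.~Joret and D.~R. Wood. Excluded forest minors and the Erd\H{o}s--P\'osa property. \emph{Combin.\ Probab.\ Comput.}, 22:700--721, 2013.

\bibitem{FLMS} F.~V. Fomin, D.~Lokshtanov, N.~Misra and S.~Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. In \emph{Proc.\ FOCS}, 2012.

\bibitem{Kaiser} T.~Kaiser. Transversals of $d$-intervals. \emph{Discrete Comput.\ Geom.}, 18:195--203, 1997.

\bibitem{Kakutani} S.~Kakutani. A generalization of Brouwer's fixed point theorem. \emph{Duke Math.\ J.}, 8:457--459, 1941.

\bibitem{KLPRRSS} E.~J. Kim, A.~Langer, C.~Paul, F.~Reidl, P.~Rossmanith, I.~Sau and S.~Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. \emph{ACM Trans.\ Algorithms}, 12(2):21, 2016.

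\bibitem{GM1} N.~Robertson and P.~D. Seymour. Graph minors. I. Excluding a forest. \emph{J. Combin.\ Theory Ser.\ B}, 35:39--61, 1983.

\bibitem{GM5} N.~Robertson and P.~D. Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin.\ Theory Ser.\ B}, 41:92--114, 1986.

\end{thebibliography}
\end{document}
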